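\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\eps}{\epsilon}
\renewcommand{\a}{\alpha}
\newcommand{\D}{\Delta}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Leb}{Leb}

\title[Critical orbits and Cremer points]
{Solution to P\'erez-Marco's conjecture on critical orbits and Cremer points}
\author{Claude}
\date{Autonomous unpublished manuscript}
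\subjclass[2020]{37 F 50, 37 F 10, 37 F 25.}

\begin{document}

\begin{abstract}
We prove that a rational map with a Cremer fixed point has a critical orbit whose time averages
converge to the Dirac mass at that point, as conjectured by P\'erez-Marco. For a Siegel disk the same
holds with the harmonic measure of the boundary. The proof rests on an a priori bound for approximate
linearizations, valid for every rational map and every irrational rotation number. We obtain it
by counting critical values and by classical distortion estimates.
\end{abstract}

\maketitle

\section{Introduction.}

Our main result is the following.

\begin{theorem}\label{thm_main}
Let $f$ be a rational map of degree $d\geq 2$ with a Cremer fixed point $z_0$, that is, an
irrationally indifferent fixed point where $f$ is not linearizable. Then $f$ has a critical point $c_0$
such that, in the weak topology,
$$
\lim_{N\to+\infty}\frac1N\sum_{j=0}^{N-1}\delta_{f^j(c_0)}=\delta_{z_0}\ .
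$$
\end{theorem}

This was conjectured by R. P\'erez-Marco in \cite[Section 2]{PM2}, as the correct form of a conjecture
of M. Lyubich (1986, \cite{L2}). No assumption is made on the rotation number or on the other critical
orbits.

\medskip

The proof treats Cremer points and Siegel disks together. For the rest of the article $f$ is a rational
map of degree $d\geq2$ with
$$
f(0)=0\ ,\qquad f'(0)=e^{2\pi i\a}\ ,\qquad \a\in\RR-\QQ\ .
$$
The point $0$ has a preimage other than itself, and we choose the coordinate so that $f(\infty)=0$.
If $f$ is linearizable at $0$, we denote by $\D$ the Siegel disk and by $\omega$ the harmonic measure of
$\partial\D$ seen from $0$. Otherwise we put $\D=\emptyset$ and $\omega=\delta_0$. Let $(p_n/q_n)$ be the
convergents of $\a$. We work with linearizations that are accurate up to time $q_n$.

\begin{definition}[Charts]\label{def_chart}
Let $q=q_n$ and $H(v)=\{w\in\CC/q\ZZ\ ;\ \Im w>v\}$. A chart of level $n$ is a univalent map
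$\phi:H(-1)\to\CC^*$, tending to $0$ when $\Im w\to+\infty$, such that for $0\leq j\leq q$ and $w\in H(0)$
$$
f^j(\phi(w))=\phi\big(w+jq\a+e_j(w)\big)\ ,
$$
where $e_j$ is holomorphic on $H(0)$ and $|e_j|\leq 1/100$.
\end{definition}

The central estimate says that all charts of high level have a uniformly small derivative. We denote by
$\sigma$ the distance on the unit sphere and by $\|D\phi\|$ the derivative measured with it.

\begin{theorem}[A priori bound]\label{thm_size}
There are $C,c>0$, depending only on $f$, such that every chart $\phi$ of large level $n$ satisfies
$$
\|D\phi(w)\|\leq Ce^{-c\sqrt n}\qquad\text{for }\ \Im w\geq 1/2\ .
$$
\end{theorem}

Let $U_n$ be the union of the sets $\phi(\{\Im w\geq1/2\})$ over all charts of level $n$, and
$$
\Lambda=\bigcap_{m}\ \overline{\bigcup_{n\geq m}U_n}\ .
$$
Theorem \ref{thm_main} is the non-linearizable case of the next two statements.

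\begin{theorem}\label{thm_lambda}
The set $\Lambda$ is compact and connected, it contains $\D\cup\{0\}$, and $f$ is a homeomorphism of
$\Lambda$. For $z\in\Lambda$ we have $\sigma(f^{q_n}(z),z)\leq Ce^{-c\sqrt n}$. Moreover, uniformly for
$z\in\Lambda-\D$,
$$
\lim_{N\to+\infty}\frac1N\sum_{j=0}^{N-1}\delta_{f^j(z)}=\omega\ .
$$
\end{theorem}

\begin{theorem}\label{thm_crit}
The set $\Lambda-\D$ contains a critical point of $f$.
\end{theorem}

Thus the critical orbit of Theorem \ref{thm_main} tends to the fixed point along a set of times of
density one, and tends to $c_0$ along the times $q_n$. In the linearizable case some critical orbit is
equidistributed for the harmonic measure of $\partial\D$, even when $\partial\D$ contains no critical point.
Periodic points are treated by passing to an iterate. For instance:

\begin{corollary}\label{cor_uni}
If $z\mapsto z^d+a$ has an irrationally indifferent cycle, then it is uniquely ergodic on the closure of
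its finite critical orbit, and Lebesgue almost every point of the Julia set is equidistributed for the
invariant measure. For a Cremer cycle this is the uniform measure on the cycle.
\end{corollary}

The idea for Theorem \ref{thm_size} is the following. Take the first $N=q_l$ points of an orbit in a chart of
level $n\geq l$. The map $f^N$ has only $O(N)$ critical values. Hence most of these points can be encircled,
together with their nearest neighbor, by a curve that stays away from the critical values. We call it a lasso.
It can be pulled back with bounded distortion to the initial point of the orbit. We show that nearest neighbors
change when $l$ increases, which forces the pulled back lassos to be different for different $l$. As they have
bounded geometry, they must occupy many scales, and all these scales are at least comparable to $\|D\phi\|$.
To pass from level $n$ to level $l$ at a cost independent of the partial quotients of $\a$, we prove an
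Extension Lemma for charts, again by means of lassos.

\section{Historical background on critical orbits and Cremer points.}

P. Fatou \cite{F} proved that each attracting or parabolic cycle of a rational map attracts a critical orbit.
For a Cremer point, or a point in the boundary of a Siegel disk, the classical argument only shows that it lies
in the closure of the postcritical set (see \cite{Mi}). R. Ma\~n\'e \cite{Ma} showed that it is accumulated by a
recurrent critical orbit. For polynomials this relation was made more precise by J. Kiwi \cite{Ki}, by
D. Childers \cite{Ch} and in \cite{BCLOS}. These results do not tell how often the critical orbit comes
close to the fixed point.

\medskip

Lyubich \cite{L2} conjectured that a Cremer point attracts a critical orbit. P\'erez-Marco, using the
hedgehogs that he constructed in \cite{PM1}, proved that no non-trivial orbit of a germ converges to an
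irrationally indifferent fixed point \cite{PM2}. This settled the problem of Briot and Bouquet and disproved
Lyubich's conjecture. He proposed instead the statement of Theorem \ref{thm_main}. Recently he proved that
non-linearizable hedgehogs are uniquely ergodic \cite{PM3}. That theorem assumes that $f$ is injective in a
neighborhood of the hedgehog, so it does not apply to an invariant set containing a critical point.

\medskip

The control of critical orbits has come from renormalization. A. Avila and D. Cheraghi \cite{AC} proved
unique ergodicity on the postcritical set for quadratic polynomials with rotation number of high type, using the
theory of Inou and Shishikura. This contains Theorem \ref{thm_main} for these maps, and it is the closest
earlier result that we know. D. Dudko and M. Lyubich \cite{DL} obtained a priori bounds for all quadratic
polynomials with an indifferent fixed point, in terms of almost invariant ``pseudo-Siegel disks''; see \cite{Li}
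for an application. Dudko, Y. Luo and R. Zhang \cite{DLZ} extended these bounds to Zakeri polynomials, the limits
of polynomials having all their critical points on the boundary of a Siegel disk of bounded type. Those bounds
give finer geometric information than Theorem \ref{thm_size}, but for special classes of maps.

\medskip

Several ideas used below have earlier sources. Charts play the role of the renormalization coordinates of
J.-Ch. Yoccoz \cite{Y} and of pseudo-Siegel disks. The scheme of starting at a deep level, and enlarging the disk
at each large partial quotient, comes from \cite{DL}, although our estimates are different. Applying the maximum
principle inside curves that are almost fixed by $f^{q_n}$ is the method of \cite{PM2}. Lemma \ref{lem_cluster}
is a variant of a lemma of I. Benjamini and O. Schramm \cite{BS}. The induction in Proposition \ref{prop_lasso}
is modelled on \cite{Ma}, and formula \eqref{eq_ext} is of the kind used by J. Becker \cite{Be} for
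quasiconformal extension.

\medskip

Besides classical function theory, the proof of Theorem \ref{thm_main} uses Sullivan's theorem and the
classification of periodic components: every Fatou component is eventually mapped into an attracting or parabolic
basin, a Siegel disk or a Herman ring (\cite{Su}, \cite{Mi}). Two more results are quoted in Section
\ref{sec_final}, for Siegel disks of bounded type and for Corollary \ref{cor_uni}.

\section{Charts.}

\subsection{Notations.}

We write $B(x,r)$ for spherical disks and $D(x,r)$ for Euclidean disks. The letters $C,c$ denote positive constants
that depend only on $f$, unless we say otherwise, and $a\asymp b$ means $c\leq a/b\leq C$. Levels are always
assumed to be large. We denote by $|x|_\ZZ$ the distance from $x$ to $\ZZ$, and we recall that
\begin{equation}\label{eq_arith}
q_{n+2}\geq 2q_n\ ,\qquad |q_n\a-p_n|<\frac1{q_{n+1}}\ ,\qquad |t\a|_\ZZ>\frac1{2q_n}\quad\text{for }0<|t|<q_n\ .
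\end{equation}
When the level $n$ is understood we write
$$
p/q=p_n/q_n\ ,\qquad F=f^{q}\ ,\qquad T=f^{q_{n-1}}\ ,\qquad \tau=q(q_{n-1}\a-p_{n-1})\ .
$$
Then $1/2<|\tau|<1$. The points $jq\a$, $0\leq j<q$, are at mutual distance more than $1/2$ in $\RR/q\ZZ$. Since
$|jq\a-jp|<1$, every point of $\RR/q\ZZ$ is within $3/2$ of one of them.

Choose $\zeta_1,\zeta_2$ with $f(\zeta_1)=\infty$, $f(\zeta_2)=\zeta_1$, and let $Z=\{\infty,\zeta_1,\zeta_2\}$.
These are three distinct points of $f^{-3}(0)-\{0\}$.

\subsection{Elementary estimates.}

For a chart $\phi$ we put $f_j(w)=w+jq\a+e_j(w)$, so that $f^j\circ\phi=\phi\circ f_j$. Since $\phi$ does not
vanish, $\phi(H(0))$ is disjoint from $Z$. In the variable $e^{2\pi iw/q}$ the map $\phi$ extends univalently to
$0$. Comparing multipliers we get $e_j(w)\to0$ when $\Im w\to+\infty$, so $e_j$ has mean zero on horizontal circles.
By Cauchy's estimate, $|e_j'(w)|\leq 1/(100\Im w)$.

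In the chart, $T$ is the translation by $\tau$ up to an error $1/100$, and $F$ is
$$
f_q(w)=w+E(w)\ ,\qquad E=q(q\a-p)+e_q\ ,\qquad |E|<2\ .
$$
The maps $f_j$ commute on $H(1/4)$ because $\phi$ is injective. Hence, on $H(1/4)$,
\begin{equation}\label{eq_comm}
E(f_j(w))-E(w)=e_j(w+E(w))-e_j(w)\ .
\end{equation}

We use Koebe's distortion and one-quarter theorems in the Euclidean metric. We also use them in the spherical metric
for univalent maps that omit three points of a fixed finite set. This reduces to the Euclidean case by a rotation
of the sphere sending to $\infty$ an omitted point which is at a definite distance from the image of the center.
In particular, if $w,w'\in H(1/4)$ are at bounded distance, then
\begin{equation}\label{eq_koebe}
|\phi'(w')|\asymp|\phi'(w)|\ ,\qquad |\phi(w')-\phi(w)|\asymp|w'-w|\,|\phi'(w)|\ ,
\end{equation}
with constants depending on the bound. For $w\in H(1)$ the disks $D(f_j(w),1/5)$, $0\leq j<q$, are disjoint.
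Therefore
\begin{equation}\label{eq_sep}
\text{the disks }\ D\big(f^j(\phi(w)),\,c|\phi'(f_j(w))|\big)\ ,\quad 0\leq j<q\ ,\ \text{ are disjoint.}
\end{equation}
Both \eqref{eq_koebe} and \eqref{eq_sep} hold also in the spherical metric, and in the Euclidean metric obtained after
a rotation sending a point of $Z$ to $\infty$.

Charts exist at each level: take $\phi(w)=\eps e^{2\pi iw/q}$ with $\eps$ small. The radius
$$
\rad\phi=\lim_{\Im w\to+\infty}|\phi(w)|\,e^{2\pi\Im w/q}
$$
is at most $4|\zeta_1|$ by the one-quarter theorem. We say that $\phi$ is \emph{maximal} if its radius is at least
$e^{-1/q}$ times the supremum of the radii of the charts of its level.

\subsection{Two lemmas on small sets.}

\begin{lemma}\label{lem_nocontr}
For each $\eta>0$ there is $\delta>0$ such that, for $n$ large, $x\in U_n$ and $k\geq0$, we have
$\diam f^k(B(x,\eta))\geq\delta$.
\end{lemma}

\begin{proof}
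Otherwise there are points $x_m\in U_{n_m}$, with $n_m\to+\infty$ and $x_m\to x$, and iterates of $B(x,\eta/2)$
whose diameters tend to $0$. Then $x$ is not in the Julia set, and its orbit does not enter a Siegel disk or a
Herman ring. So $x$ is in an attracting or parabolic basin, and $\|Df^k\|\to0$ uniformly near $x$. But
$F\circ\phi=\phi\circ f_q$ and \eqref{eq_koebe} give $\|Df^{q_n}\|\asymp1$ on $U_n$, a contradiction.
\end{proof}

We fix $0<\eta_0<1/20$ with the following properties. The image by $f$ of a set of diameter at most $2\eta_0$ has
diameter less than $1/10$. If a Jordan domain has diameter at most $2\eta_0$ and no critical value on its
boundary, then the components of its preimage are Jordan domains of diameter less than $1/10$.

\begin{lemma}\label{lem_max}
Let $\Omega$ be a Jordan domain of diameter at most $2\eta_0$. Assume that, for $0\leq k\leq l$, the set
$f^k(\partial\Omega)$ lies in an open disk $O_k$ of radius at most $\eta_0$. Then $f^k(\Omega)\subset O_k$ for
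$0\leq k\leq l$.
\end{lemma}

\begin{proof}
By induction, the open set $f^k(\Omega)$ has diameter less than $1/10$. Its boundary lies in $O_k$. The complement
of $O_k$ is connected and too large to be contained in $f^k(\Omega)$, so it is disjoint from it.
\end{proof}

\section{Lassos.}

We start with a counting lemma that involves no dynamics. Throughout this section $z_0,\ldots,z_{N-1}$ are points
of the sphere and $0<s_j\leq\pi$ are numbers such that the disks $B(z_j,s_j/2)$ are disjoint. We fix $A\geq4$,
and \emph{in this section the constants may depend on $A$}.

\begin{lemma}\label{lem_cluster}
There is $m_0=m_0(A,d)$ with the following property. Let $V$ be a family of at most $2dN$ points, with repetitions
allowed. For at least $9N/10$ indices $j$, all but $m_0$ of the members of $V$ that lie in $B(z_j,As_j)$ are contained
in a single disk of radius $s_j/100$.
\end{lemma}

\begin{proof}
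Let $\eps=1/100$. Say that a finite set $X$ \emph{splits} $j$ if $B(z_j,2As_j)$ contains two points of $X$ at
distance at least $\eps s_j/2$. We claim that $X$ splits at most $C\,\#X$ indices.

Order $X=\{x_1,x_2,\ldots\}$ so that at each step the distance $t_k$ from $x_k$ to $\{x_1,\ldots,x_{k-1}\}$ is as
large as possible, with $t_1=+\infty$. The sequence $(t_k)$ is non-increasing, and for every $t>0$ each point of
$X$ is within $t$ of some $x_k$ with $t_k\geq t$. If $X$ splits $j$, take $t=\eps s_j/8$. We get two distinct points
$x_k$ with $t_k\geq t$ in $B(z_j,3As_j)$, and the later one satisfies $t_k\leq6As_j$. So $s_j\asymp t_k$ and
$\sigma(z_j,x_k)\leq Ct_k$. For a given $k$ this holds for a bounded number of indices $j$, by disjointness and area.
The claim follows.

Now cover $B(z_j,As_j)$ by $P=P(A)$ disks of radius $\eps s_j/10$ centered in it. Take $m_0>P$, and call a disk
heavy if it contains at least $m_0/P$ members of $V$. Suppose that the conclusion fails for $j$. Then there is a heavy
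disk, and there is a second one which is not contained in the disk of radius $\eps s_j$ concentric with the first.
They are at distance at least $\eps s_j/2$. Form $X$ by keeping each member of $V$ independently with probability
$P/m_0$. Then $X$ splits $j$ with probability at least $(1-1/e)^2>1/3$. Taking expectations in the claim, the
conclusion fails for at most $3C\cdot2dNP/m_0$ indices. This is at most $N/10$ when $m_0$ is large.
\end{proof}

Let $V_N$ be the family of the points $f^k(a)$, where $a$ is a critical point and $1\leq k\leq N$. It has at most
$2dN$ members and it contains the critical values of $f^k$ for $k\leq N$.

A \emph{lasso} at $j$ consists of two disks $B^-\subset B^+$ centered at $z_j$, with radii in $[s_j/4,s_j/2]$ and in
$[As_j/2,3As_j/4]$ respectively, and of a path $\Gamma$ which turns $d^{20d}$ times around $\partial B^-$, follows a
radius to $\partial B^+$, and turns once around $\partial B^+$.

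\begin{lemma}\label{lem_typical}
There is $0<\kappa<1/4$, depending only on $A$ and $d$, such that for $N$ large at least $7N/10$ indices $j$ have
the following properties:
\begin{itemize}
\item $s_j\leq N^{-1/3}$.
\item $B(z_j,s_j/2)$ contains at most $20d$ members of $V_N$.
\item There is a lasso at $j$ whose path is at distance at least $2\kappa s_j$ from $V_N$.
\end{itemize}
\end{lemma}

\begin{proof}
By disjointness, each of the first two properties fails for at most $N/10$ indices. Let $j$ satisfy the first one
and the conclusion of Lemma \ref{lem_cluster}. The path has to avoid one disk of radius $(1/100+2\kappa)s_j$ and
$m_0$ disks of radius $2\kappa s_j$. When $\kappa m_0$ is small, this excludes less than half of the choices for each
of the two radii and for the direction of the radial segment.
\end{proof}

We call these indices \emph{typical}, and we fix such a lasso for each of them.

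\begin{proposition}[Pulling back a lasso]\label{prop_lasso}
There is $c_A>0$ such that the following holds for each $0<\eta\leq\eta_0$, when $N$ and $n$ are large. Let $j$ be
typical, and let $y_0=z_j,y_1,\ldots,y_l$ be points of $U_n$ with $f(y_{k+1})=y_k$ and $l\leq N$. Let $B_k$ be the
component of $f^{-k}(B^-)$ that contains $y_k$. Then there are paths $\Gamma_k$ and open sets $W_k$, $0\leq k\leq l$,
such that:
\begin{enumerate}
\item[(a)] $\Gamma_0=\Gamma$, $f\circ\Gamma_{k+1}=\Gamma_k$, and $\Gamma_k$ starts on $\partial B_k$.
\item[(b)] $W_0\subset B(z_j,As_j)$ and $f(W_{k+1})\subset W_k$.
\item[(c)] $W_k$ contains the neighborhood of radius $c_A\diam W_k$ of $B_k\cup\Gamma_k$.
\item[(d)] $\diam W_k<\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $s=s_j$. Since $f(\partial B_{k+1})=\partial B_k$ and $\Gamma$ avoids $V_N$, we can choose lifts satisfying
(a). For each value $t$ of the parameter, let $g_{k,t}$ be the branch of $f^{-k}$ on $B(\Gamma(t),2\kappa s)$ that
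sends $\Gamma(t)$ to $\Gamma_k(t)$. Put
$$
W_k=B_k\cup\bigcup_t g_{k,t}\big(B(\Gamma(t),\kappa s)\big)\ .
$$
Then (b) holds. Fix four distinct cycles of $f$. For $N$ large the disk $B(z_j,As)$ meets at most one of them, so
the maps $g_{k,t}$ omit the other three and Koebe's estimates apply. The length of $\Gamma$ is at most $Cs$.
Hence, for fixed $k$, the numbers $s\|Dg_{k,t}(\Gamma(t))\|$ are all comparable to one number $r_k$. The union
over $t$ in the definition of $W_k$ has diameter at most $Cr_k$ and contains the $cr_k$-neighborhood of $\Gamma_k$.

We prove by induction that $B_k$ is a Jordan domain of diameter less than $1/10$ and that (c) and (d) hold. The
first assertion is clear for $k=0$. For $k\geq1$ it follows from the induction hypothesis and the choice of $\eta_0$.
If $B_m$ contains a critical point $a$, with $1\leq m\leq k$, then the member $f^m(a)$ of $V_N$ lies in $B^-$. This
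happens for at most $20d$ values of $m$, so $f^k:B_k\to B^-$ has degree at most $d^{20d}$. Therefore $\Gamma_k$
covers all of $\partial B_k$, and $\diam B_k=\diam\partial B_k\leq Cr_k$. This gives (c), with a constant independent
of $\eta$.

By (b) and (c), $f^k$ maps $B(y_k,c_A\diam W_k)$ into a set of diameter at most $2AN^{-1/3}$. Lemma \ref{lem_nocontr},
applied with $c_A\eta$, now gives (d) for $N$ and $n$ large.
\end{proof}

We will apply this Proposition in Section \ref{sec_size}, and twice in the following situation. Given a chart $\phi$,
take $N=q$ and
\begin{equation}\label{eq_standard}
w_j=f_j(4i)\ ,\qquad z_j=\phi(w_j)\ ,\qquad s_j=c\|D\phi(w_j)\|\ ,
\end{equation}
where $c$ is independent of $A$ and so small that $B(z_j,s_j)\subset\phi(D(w_j,1/5))$. Fix a typical $j$. The map
$G=\phi\circ f_q^{-1}\circ\phi^{-1}$ is a branch of $F^{-1}$ on $B(z_j,s_j)$, and the points $y_k=f^{q-k}(G(z_j))$,
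$0\leq k\leq q$, belong to $U_n$. We refer to the resulting $\Gamma_k$ and $W_k$ as a \emph{standard pullback}
for $\phi$. Observe that $B_q=G(B^-)$, so $\Gamma_q$ is obtained by continuing $G$ along $\Gamma$.

\section{The Extension Lemma.}

We show that a chart in which $F$ is very close to the identity can be enlarged. We state this in contrapositive form.

\begin{lemma}[Extension Lemma]\label{lem_ext}
There is $\eps_0>0$ such that, for every maximal chart of large level, each path joining the two sides of the strip
$\{2\leq\Im w\leq3\}$ within this strip contains a point where $|E|\geq\eps_0$.
\end{lemma}

\subsection{Flat sequences.}

We will argue with sequences of charts $\phi$ whose levels tend to infinity. We omit the index of the sequence, and
$o(1)$ refers to the limit along it. Consider also points $w$ with $3\leq\Im w\leq5$, and put $x=\phi(w)$ and
$r=|\phi'(w)|$. We say that the sequence $(\phi,w)$ is \emph{flat} if, for each $R>0$, the map $F$ is eventually
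holomorphic and injective on $D(x,Rr)$.

\begin{lemma}\label{lem_flat}
{\rm (a)} Assume that, for each $R$, eventually $F$ is injective on $B(x,R\|D\phi(w)\|)$ and both this disk and its
image lie in $B(x,1)$. Then the sequence is flat.

{\rm (b)} For a flat sequence and fixed $R$, the maps $f^j$, $0\leq j\leq q$, are eventually holomorphic on $D(x,Rr)$.
Uniformly in $j$ and in $y\in D(x,Rr)$ we have
$$
\frac{(f^j)'(y)}{(f^j)'(x)}\to1\ ,\qquad F'(y)\to1\ ,\qquad T'(y)\to1\ .
$$
\end{lemma}

\begin{proof}
(a) Let $\rho=\|D\phi(w)\|$. We have $\|DF(x)\|\asymp1$ and $\sigma(F(x),x)\leq C\rho$. By Koebe's estimates, in a
rotated coordinate centered at $x$, eventually $F(B(x,R\rho))\subset B(x,CR\rho)$ for each fixed $R\geq1$. None of
the disks in the hypothesis contains $\infty$, because $F(\infty)=0$ and $\sigma(0,\infty)>2$. So
$\sigma(x,\infty)/\rho\to+\infty$. It follows that $F$ has no pole in these disks, and that the two metrics are
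asymptotically proportional on them.

(b) In the same way $F(D(x,Rr))\subset D(x,CRr)$. Suppose that $f^j(y)=\infty$ with $y\in D(x,Rr)$ and $j<q$. Then
$F(y)=0=F(0)$ and $0\in D(x,CRr)$. By injectivity $y=0$, which is absurd. Hence, for every $R$, all the $f^j$ are
eventually holomorphic on $D(x,Rr)$, and they are injective there because $F$ is. The first limit follows from the
distortion theorem. For a fixed large $h$, the distortion theorem for $\phi$ on $D(w+ih,h)$ and the bound on $e_j'$
show that $F'$ and $T'$ are $1+O(1/h)$ at $\phi(w+ih)$. This point lies in $D(x,Rr)$ for some $R=R(h)$. Since $h$ is
arbitrary, the other two limits follow from the first.
\end{proof}

\subsection{Proof of the Extension Lemma.}

Assume that there is a sequence of maximal charts, with levels tending to infinity, and of paths crossing the strip
on which $E=o(1)$. We construct charts with a larger radius.

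\medskip

\textit{Step 1: $E=o(1)$ on $H(1)$.} Let $u$ be the real part of the initial point of the path. The functions
$E(u+\cdot)$ are bounded, and any limit vanishes on a non-trivial continuum, hence identically. So $E=o(1)$ on the
rectangle $|\Re w-u|\leq2$, $1/2\leq\Im w\leq2$. By \eqref{eq_comm} we have $|E\circ f_j|\leq2|E|$ there. The images
of the rectangle by the $f_j$ cover the circle $\Im w=1$, and we conclude by the maximum principle. Letting
$\Im w\to+\infty$ we see that $q(q\a-p)=o(1)$, so also $e_q=o(1)$ on $H(1)$.

\medskip

\textit{Step 2: Averaging.} Let $\Psi(w)=w+\frac1q\sum_{k=0}^{q-1}e_k(w)$. The sum $e_j(w)+e_k(f_j(w))$ equals
$e_{j+k}(w)$ if $j+k<q$, and it equals $e_l(w)+e_q(f_l(w))$ if $j+k=q+l$ with $l\geq0$. Summing over $k$,
$$
\Psi(f_j(w))=\Psi(w)+jq\a+\frac1q\sum_{l=0}^{j-1}e_q(f_l(w))\ .
$$
On $H(1)$ we have $|\Psi-\id|\leq1/100$ and $|\Psi'-1|\leq1/100$. So $\psi=\phi\circ\Psi^{-1}$ is defined and
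univalent on $H(2)$, and by Step 1
\begin{equation}\label{eq_psi}
f^j(\psi(w))=\psi(w+jq\a+o(1))\qquad\text{uniformly for }w\in H(3)\ ,\ 0\leq j\leq q\ .
\end{equation}

\medskip

\textit{Step 3: The sequence is flat for every choice of the points $w$.} Fix $A\geq4$ and take a standard pullback
with $\eta=\eta_0$. Write $s=s_j$. By Step 1, $G$ moves the points of $B(z_j,s)$ by $o(s)$. Continue $G$ along
$\Gamma$, through a chain of boundedly many disks $B(\Gamma(t),2\kappa s)$. After rescaling by $1/s$ these univalent
branches form normal families. By the identity theorem, applied from each disk to the next, they all move the points
of $B(\Gamma(t),\kappa s)$ by $o(s)$.

In particular, the branches at the beginning and at the end of the turn around $\partial B^+$ have overlapping
images, so they coincide. The last part of $\Gamma_q$ is therefore a Jordan curve that follows $\partial B^+$ at
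distance $o(s)$. It bounds a small Jordan domain $\Omega\supset B(z_j,As/3)$. We have
$f^k(\partial\Omega)\subset W_{q-k}$ for $0\leq k\leq q$, so Lemma \ref{lem_max} gives $F(\Omega)\subset B(z_j,As)$.
In a rotated coordinate centered at $z_j$, the function $F-\id$ is then holomorphic on $\Omega$. It is $o(s)$ on
$\partial\Omega$, hence on $\Omega$. By Cauchy's estimate $F$ is eventually injective on $B(z_j,As/4)$.

Now let $A$ tend to infinity slowly enough. By Lemma \ref{lem_flat}(a) we get a flat sequence $(\phi,w)$, with $w$
one of the points $w_j$ of \eqref{eq_standard}, such that $F-\id=o(r)$ on $D(x,Rr)$ for each $R$. The maps $f^k$,
$k\leq q$, commute with $F$, and by Lemma \ref{lem_flat}(b) they are asymptotically affine on these disks. So the same
estimate holds with $f_k(w)$ in place of $w$, uniformly in $k$. Every point with imaginary part in $[3,5]$ is at
bounded distance from some $f_k(w)$, and the assertion follows from \eqref{eq_koebe}.

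By Lemma \ref{lem_flat}(b) we conclude that, for fixed $h\geq4$ and $R$,
\begin{equation}\label{eq_affine}
\frac{(f^j)'(y)}{(f^j)'(x)}\to1\ ,\quad T'(y)\to1\qquad\text{for }x=\psi(u+ih)\ ,\ y\in D(x,R|\psi'(u+ih)|)\ ,
\end{equation}
uniformly in $u\in\RR$, in $y$ and in $0\leq j\leq q$.

\medskip

\textit{Step 4: $\psi$ has small non-linearity at a large height.} Let $\nu$ be any limit of functions
$(\psi''/\psi')(u+\cdot)$, with $u$ real and depending on the term of the sequence. By Koebe's estimates
$|\nu(w)|\leq4/(\Im w-2)$. We may assume that $\tau$ converges to a limit $\tau_*$, and then $1/2\leq|\tau_*|\leq1$. We have
$T(\psi(w))=\psi(w+\tau+o(1))$ by \eqref{eq_psi}, and $T'\to1$ by \eqref{eq_affine}. So $\nu$ has period $\tau_*$.
By the Schwarz lemma in the variable $e^{2\pi iw/|\tau_*|}$ we get $|\nu(w)|\leq2e^{-2\pi(\Im w-4)}$ for
$\Im w\geq4$. From now on $h$ is a large constant. We have, eventually,
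\begin{equation}\label{eq_nonlin}
|\psi''/\psi'|\leq e^{-h}\qquad\text{on }\ |\Im w-h|\leq1\ .
\end{equation}

\medskip

\textit{Step 5: A non-holomorphic extension.} Define $\hat\psi=\psi$ on $H(h)$, and
\begin{equation}\label{eq_ext}
\hat\psi(u+iv)=\psi(u+ih)+i(v-h)\,\psi'(u+ih)\qquad\text{for }-h\leq v\leq h\ .
\end{equation}
This map is $C^1$. In the strip $|v|\leq h$ its differential is $\psi'(u+ih)(1+O(he^{-h}))$, so it is an orientation
preserving local diffeomorphism. Its Beltrami coefficient is $0$ above the strip, and in the strip it is
$$
\mu=\frac b{1+b}\ ,\qquad b=\frac i2\,(v-h)\,\frac{\psi''}{\psi'}(u+ih)\ .
$$
By \eqref{eq_nonlin} and Cauchy's estimate, $\mu$ and its Lipschitz constant are $O(he^{-h})$. By \eqref{eq_affine}
and \eqref{eq_psi}, for $w=u+iv$ in the strip,
\begin{align*}
f^j(\hat\psi(w))&=f^j(\psi(u+ih))+i(v-h)\,(f^j\circ\psi)'(u+ih)\,(1+o(1))\\
&=\hat\psi(w+jq\a)+o\big(|\psi'(u+jq\a+ih)|\big)\ .
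\end{align*}
Hence \eqref{eq_psi} holds for $\hat\psi$ on $H(1-h)$.

We claim that $\hat\psi$ is injective on the disk $H(-h)\cup\{+i\infty\}$, where $\hat\psi(+i\infty)=0$. Let
$v_*\leq h$ be the infimum of the $v\geq -h$ such that it is injective on $H(v)\cup\{+i\infty\}$, and suppose that
$v_*>-h$. By compactness and local injectivity, two distinct points of the closed disk bounded by $\Im w=v_*$ have
the same image $x$. Since $\hat\psi$ is open and is injective in the interior, both points are on the boundary circle.
Their upper half-neighborhoods have disjoint images, so the vectors $\partial_u\hat\psi$ at the two points have opposite
directions. On the other hand, \eqref{eq_psi}, \eqref{eq_affine} and \eqref{eq_nonlin} give, at each of the two points,
$$
T(x)-x=\tau\,\partial_u\hat\psi\cdot\big(1+O(he^{-h})+o(1)\big)\ .
$$
So the two directions are almost equal. This contradiction proves the claim.

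\medskip

\textit{Step 6: Straightening.} Multiply $\mu$ by a smooth cutoff function of $v$, equal to $1$ for $v\geq1-h$ and to
$0$ for $v\leq-h$. We need a solution of the Beltrami equation with bounds independent of $q$. For a function $g$ on
$\CC$, supported in $|\Im\zeta|\leq h$ and with finite H\"older norm $\|g\|_{C^{1/2}}$, put
$$
\mathcal Pg(w)=\frac1\pi\iint g(\zeta)\left(\frac1{w-\zeta}-\frac1{w-\zeta+4ih}\right)d\Re\zeta\,d\Im\zeta\ ,
\qquad\Im w>-2h\ .
$$
The second term of the kernel has no singularity in this range, and the whole kernel is $O(h/|w-\zeta|^2)$ for
$|w-\zeta|\geq8h$. So $\bar\partial\mathcal Pg=g$, the operator $\mathcal P$ preserves periodicity, and the local
H\"older estimate for the Cauchy transform gives $\|\mathcal Pg\|_{C^{3/2}}\leq Ch^2\|g\|_{C^{1/2}}$. For $h$ large the
equation $g=\mu(1+\partial\mathcal Pg)$ is solved by a Neumann series. The map $\chi=\id+\mathcal Pg$ commutes with the
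translation by $q$ and satisfies
$$
\bar\partial\chi=\mu\,\partial\chi\ ,\qquad\|\chi-\id\|_{C^1}\leq Ch^3e^{-h}<10^{-3}\ .
$$
In particular $\chi$ is injective. Thus
$$
\phi^+(w)=\hat\psi\big(\chi^{-1}(w-ih/2)\big)
$$
is holomorphic, injective and non-vanishing on $H(-1)$. By Step 5 it satisfies the equation of Definition
\ref{def_chart} with errors at most $2\cdot10^{-3}+o(1)$. These errors are holomorphic because $\phi^+$ is univalent.
So $\phi^+$ is eventually a chart. For $\Im w$ large we have $\phi^+(w)=\phi(w')$ with $|w'-(w-ih/2)|\leq1$. Hence
$$
\rad\phi^+\geq e^{2\pi(h/2-1)/q}\rad\phi>e^{1/q}\rad\phi\ ,
$$
which contradicts the maximality of $\phi$. \qed

\subsection{Descent.}

We can now go down one level at a bounded cost, however large $q_{n+1}/q_n$ is.

\begin{proposition}\label{prop_descent}
There is $v_0>0$ such that, for $n$ large and for each chart $\psi$ of level $n+1$, there is a chart $\phi$ of level
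$n$ with $\psi(\{\Im w\geq v_0\})\subset\phi(H(2))$.
\end{proposition}

\begin{proof}
Let $v_0$ be large and $M=q_{n+1}/q_n$. If $3M<v_0$, take $\phi(w)=\psi(M(w+i))$.

If $3M\geq v_0$, take for $\phi$ a maximal chart of level $n$. In the coordinate $\psi$, the map $F=f^{q_n}$ moves
points by less than $2$, while by \eqref{eq_arith} the map $T=f^{q_{n-1}}$ moves them by at least
$M/2-1\geq v_0/10$. Let $\Im w\geq v_0$ and $x=\psi(w)$. Koebe's estimates on $D(w,v_0/10)$ give
$$
|F(x)-x|\leq C|\psi'(w)|\leq\frac{C}{v_0}\,|T(x)-x|\ ,
$$
with constants independent of $v_0$. If also $x=\phi(w')$ with $\Im w'\geq2$, then \eqref{eq_koebe} turns this into
$|E(w')|\leq C/v_0$, which is less than $\eps_0$ for $v_0$ large.

Suppose that $\psi(w)\notin\phi(H(2))$. The image by $\psi$ of the vertical half-line above $w$ tends to $0$. So it
contains the image by $\phi$ of a path crossing $\{2\leq\Im w'\leq3\}$. This contradicts Lemma \ref{lem_ext}.
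\end{proof}

Start from a chart $\phi_n$ of level $n$ and a point $x_n=\phi_n(w_n)$ with $\Im w_n\geq2$. Applying the Proposition
repeatedly, we get charts $\phi_m$ of all large levels $m<n$ and points
$$
x_m=\phi_{m+1}(w_{m+1}+iv_0)=\phi_m(w_m)\ ,\qquad\Im w_m\geq2\ .
$$
We call this a \emph{descent} from $x_n$. By \eqref{eq_koebe}, in any of the metrics considered there,
\begin{equation}\label{eq_step}
|f^j(x_{m+1})-f^j(x_m)|\leq C\,|\phi_{m+1}'(f_j(w_{m+1}+iv_0))|\qquad\text{for }0\leq j\leq q_{m+1}\ .
\end{equation}

\section{The a priori bound.}\label{sec_size}

Fix a chart $\phi_n$ of large level $n$ and a point $z=\phi_n(w_n)$ with $\Im w_n\geq2$. Put $z_j=f^j(z)$. For a level
$l$ with $n/2\leq l\leq n$, and $N=q_l$, we let
$$
s_j=\min\{\sigma(z_j,z_k)\ ;\ 0\leq k<N\ ,\ k\neq j\}\ ,\qquad 0\leq j<N\ .
$$
The disks $B(z_j,s_j/2)$ are disjoint. The next lemma says that a shift of time $t$ which is not a good return
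time for the rotation is seldom a good return time for the orbit.

\begin{lemma}[Nearest neighbors]\label{lem_neighbors}
Let $t\in\ZZ$ and $K\geq n^{10}$ satisfy $N|t\a|_\ZZ\geq10K$. The number of indices $j$ with $0\leq j,j+t<N$ and
$\sigma(z_j,z_{j+t})\leq4s_j$ is at most $CN/\log K$.
\end{lemma}

\begin{proof}
Take a descent $(x_m)$ from $x_n=z$. Write $\phi=\phi_l$, $y_j=f^j(x_l)=\phi(f_j(w_l))$ and $\beta=tN\a$. Cover the
horizontal circle through $w_l$ by at most $2N/K$ arcs of length $K$. Fix one arc $I$, and let $J$ be the set of
indices with $0\leq j,j+t<N$ and $w_l+jN\a\in I$. It is enough to bound by $CK/\log K$ the number of $j\in J$ that
satisfy the inequality.

Let $Q$ be the square of side $2K$ above $I$ such that $I$ is the middle half of its base, and let $w_*$ be its center.
The closed squares $Q$ and $Q+\beta$ are disjoint in the cylinder. Some point of $Z$ is at a definite distance from both
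$\phi(w_*)$ and $\phi(w_*+\beta)$. We send it to $\infty$ by a rotation, and we use the new Euclidean coordinate. All
charts remain holomorphic on $H(0)$. Put
$$
g(w)=\phi(w+\beta)-\phi(w)\ ,\qquad\delta=|g(w_*)|\ ,\qquad L=K^{1/10}\ .
$$
Then $|\phi(w_*)|\leq C$, $\delta\leq C$, and $g$ does not vanish on $Q$.

\medskip

We first show that for all but $CK/\log L$ indices $j\in J$,
\begin{equation}\label{eq_apart}
y_j,\ y_{j+t}\in D(\phi(w_*),L\delta)\qquad\text{and}\qquad|y_{j+t}-y_j|\geq\delta/L\ .
\end{equation}
If $S(\zeta)=\zeta+\cdots$ is univalent in $\DD$ and continuous on $\overline\DD$, then $\log|S|$ has mean zero on the
unit circle and is at least $-\log4$ there. So $\log^+|S|$ has mean at most $\log4$. By the one-quarter theorem,
$K|\phi'(w_*)|$ and $K|\phi'(w_*+\beta)|$ are at most $C\delta$. Let $\lambda$ be the harmonic measure of $\partial Q$
seen from $w_*$. Using a conformal map from $\DD$ to $Q$ we get
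$$
\int\log^+\frac{|\phi(w)-\phi(w_*)|}{\delta}\,d\lambda\leq C\ ,\qquad
\int\log^+\frac{|\phi(w+\beta)-\phi(w_*+\beta)|}{\delta}\,d\lambda\leq C\ .
$$
So $\int\log^+|g/\delta|\,d\lambda\leq C$. The function $\log|g/\delta|$ is harmonic and vanishes at $w_*$. Hence its
negative part also has bounded integral. Therefore, outside a subset of $\partial Q$ of measure at most $C/\log L$,
\begin{equation}\label{eq_good}
|\phi(w)-\phi(w_*)|\leq\sqrt L\,\delta\ ,\qquad\delta/\sqrt L\leq|g(w)|\leq\sqrt L\,\delta\ .
\end{equation}
The horizontal segments of length $1/2$ centered at the points $w_l+jN\a$, $j\in J$, are disjoint, and each has measure
at least $c/K$. So all but $CK/\log L$ of them contain a point $w$ satisfying \eqref{eq_good}. For such $j$ and $w$, let
$\rho=|\phi'(w)|+|\phi'(w+\beta)|$. By Koebe's estimates, $|y_j-\phi(w)|$ and $|y_{j+t}-\phi(w+\beta)|$ are at most
$C\rho$, while $|g(w)|$ and $|y_{j+t}-y_j|$ are at least $c\rho$. Thus $|y_{j+t}-y_j|\asymp|g(w)|$ and
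$|y_j-\phi(w)|\leq C|g(w)|$. As $L$ is large, \eqref{eq_apart} follows.

\medskip

Next we follow the descent backwards, from the points $y_j$ to the points $z_j$. Let $\mathcal D=D(\phi(w_*),2L\delta)$.
Say that an index $k<N$ \emph{jumps} at the level $m$, $l\leq m<n$, if
$$
f^k(x_m)\in\mathcal D\qquad\text{and}\qquad|f^k(x_{m+1})-f^k(x_m)|\geq\frac{\delta}{4nL}\ .
$$
By \eqref{eq_step}, and by \eqref{eq_sep} for $\phi_{m+1}$, the corresponding points $f^k(x_m)$ are the centers of
disjoint disks of radius $c\delta/(nL)$. Comparing areas, at most $Cn^2L^4$ indices jump at a given level. So at most
$Cn^3L^4$ indices ever jump. If $j$ satisfies \eqref{eq_apart} and neither $j$ nor $j+t$ jumps, then, by induction on
$m$, the two points stay in $\mathcal D$ and each moves by at most $\delta/(4L)$ in total. Thus
$$
z_j,\ z_{j+t}\in\mathcal D\ ,\qquad|z_{j+t}-z_j|\geq\frac{\delta}{2L}\ .
$$
Since $\mathcal D\subset D(0,CL)$, we get $\sigma(z_j,z_{j+t})\geq c\delta/L^3$. If moreover
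$\sigma(z_j,z_{j+t})\leq4s_j$, then $s_j\geq c\delta/L^3$. The disks $B(z_j,s_j/2)$ are disjoint and $\mathcal D$ has
spherical diameter at most $8L\delta$. So this happens for at most $CL^8$ indices.

The total count is at most $C(K/\log L+n^3L^4+L^8)\leq CK/\log K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_size}]
By \eqref{eq_koebe} it is enough to bound $\rho=\|D\phi_n(w_n)\|$ for $\Im w_n\geq2$. Let
$P=\lfloor c_1\sqrt n\rfloor$, where $0<c_1\leq1/4$ is a small constant. Consider the levels
$$
l_a=\lceil n/2\rceil+a\lfloor\sqrt n\rfloor\ ,\qquad N_a=q_{l_a}\ ,\qquad1\leq a\leq P\ .
$$
At stage $a$ we use the points $z_0,\ldots,z_{N_a-1}$, their numbers $s_j$, and lassos with $A=4$. We choose by
induction a typical index $j_a$ and an integer $t_a$, $0<|t_a|<N_a$, such that $z_{j_a+t_a}$ is a nearest neighbor of
$z_{j_a}$ at stage $a$, and such that for $a<b$
\begin{equation}\label{eq_new}
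j_a<j_b\qquad\text{and}\qquad\sigma(z_{j_b},z_{j_b+t_a})>4s_{j_b}\ ,
\end{equation}
where $s_{j_b}$ is computed at stage $b$. This is possible. Indeed, by \eqref{eq_arith},
$$
N_b|t_a\a|_\ZZ\geq\frac{N_b}{2N_a}\geq 2^{\sqrt n/2-3}\ .
$$
So, by Lemma \ref{lem_neighbors}, each earlier $t_a$ excludes at most $CN_b/\sqrt n$ of the indices in
$[N_{b-1},N_b-N_{b-1})$. For $c_1$ small they exclude at most $N_b/4$ in total. The indices outside this interval are
a proportion $o(1)$, and at least $7N_b/10$ indices are typical.

Apply Proposition \ref{prop_lasso} at stage $a$, with $\eta=\eta_0$ and $y_k=z_{j_a-k}$ for $0\leq k\leq j_a$. Denote by
$\gamma_a$ and $\Omega_a$ the last path and the last open set that it provides, and let $\delta_a=\diam\Omega_a$. Then
$z\in\Omega_a$, and $\Omega_a$ contains the $c_4\delta_a$-neighborhood of $\gamma_a$. We have
\begin{equation}\label{eq_range}
c\rho\leq\delta_a\leq1\ .
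\end{equation}
To see the first inequality, write $j=j_a$. By \eqref{eq_sep}, $s_j\geq c\|D\phi_n(f_j(w_n))\|$. So there is a constant
$c_2>0$ such that $f^j$ maps $\phi_n(D(w_n,c_2))$ into $B(z_j,s_j/4)\subset B^-$. Hence
$\phi_n(D(w_n,c_2))\subset\Omega_a$.

\medskip

We claim that $\gamma_a\not\subset\Omega_b$ for $a<b$. Suppose the contrary, and let $B^+$ be the outer disk of the lasso
of stage $a$. Then $\partial B^+\subset f^{j_a}(\gamma_a)\subset f^{j_a}(\Omega_b)$. So the iterates
$f^k(\partial B^+)$, $0\leq k\leq j_b-j_a$, lie in the successive sets $W$ of stage $b$. These have diameter less
than $\eta_0$, and the final one is contained in $B(z_{j_b},4s_{j_b})$. By Lemma \ref{lem_max},
$$
f^{j_b-j_a}(B^+)\subset B(z_{j_b},4s_{j_b})\ .
$$
But $B^+$ contains $z_{j_a+t_a}$, whose image is $z_{j_b+t_a}$. This contradicts \eqref{eq_new} and proves the claim.

\medskip

Consider now the stages $a$ for which $\delta_a$ lies in a given interval $[\delta,2\delta]$. The compact sets $\gamma_a$
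are contained in the closed disk of center $z$ and radius $2\delta$. By the claim, they are at mutual Hausdorff distance
at least $c_4\delta$. Cover this disk by a bounded number of sets of diameter less than $c_4\delta$. Two of the $\gamma_a$
cannot meet exactly the same sets of the covering, so the number of these stages is bounded. By \eqref{eq_range} we
conclude that
$$
\lfloor c_1\sqrt n\rfloor=P\leq C\left(1+\log^+\frac1\rho\right)\ ,
$$
which is the desired bound.
\end{proof}

\section{Proof of the main Theorem.}\label{sec_final}

It remains to prove Theorems \ref{thm_lambda} and \ref{thm_crit}. The bound of Theorem \ref{thm_size} is summable over
the levels. This allows us to shadow every orbit in $\Lambda$, at every level, by an orbit in a chart.

\begin{lemma}\label{lem_shadow}
Let $z\in\Lambda$. For each large $m$ there are a chart $\phi_m$ of level $m$ and a point $w_m$, with $\Im w_m\geq2$,
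such that
$$
\sigma\big(f^j(z),\phi_m(w_m+jq_m\a)\big)\leq Ce^{-c\sqrt m}\qquad\text{for }0\leq j\leq q_m\ .
$$
\end{lemma}

\begin{proof}
The point $z$ is a limit of points $x_n=\phi_n(w_n)$, with $n\to+\infty$ along a subsequence. By Theorem \ref{thm_size}
the limit does not change if we add $2i$ to $w_n$, so we assume $\Im w_n\geq2$. Given $m$, choose $n>m$ so large that
$\sigma(f^j(z),f^j(x_n))\leq e^{-m}$ for $j\leq q_m$, and take a descent from $x_n$. By \eqref{eq_step} and Theorem
\ref{thm_size},
$$
\sigma(f^j(x_n),f^j(x_m))\leq C\sum_{k>m}e^{-c\sqrt k}\ .
$$
Finally $f^j(x_m)$ is within $Ce^{-c\sqrt m}$ of $\phi_m(w_m+jq_m\a)$. The result follows, with a smaller $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lambda}]
Each set $U_n\cup\{0\}$ is connected and $0\in\overline{U_n}$. So $\Lambda$ is a decreasing intersection of compact
connected sets containing $0$. If $\D\neq\emptyset$, let $h_\D:\DD\to\D$ be a conformal linearizing map. Then
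$w\mapsto h_\D(e^{2\pi i(w+i)/q_n})$ is a chart of level $n$ for every $n$, so $\D\subset\Lambda$.

We have seen that each $z\in\Lambda$ is a limit of points $\phi_n(w_n)$ with $\Im w_n\geq2$. Their images by $f$ are in
$U_n$, so $f(\Lambda)\subset\Lambda$. Lemma \ref{lem_shadow} for $j=0$ and $j=q_m$, together with Theorem \ref{thm_size},
gives $\sigma(f^{q_m}(z),z)\leq Ce^{-c\sqrt m}$. Since $f^{q_m}\to\id$ on $\Lambda$, the map $f:\Lambda\to\Lambda$ is
injective and has dense image. So it is a homeomorphism, and the compact set $\Lambda-\D$ is invariant.

\medskip

Take any sequence of points $z^{(m)}\in\Lambda-\D$, and let
$$
\mu_m=\frac1{q_m}\sum_{j=0}^{q_m-1}\delta_{f^j(z^{(m)})}\ .
$$
It is enough to prove that $\mu_m\to\omega$. Indeed, the averages of length $q_m$ then converge uniformly on
$\Lambda-\D$, and an orbit of length $N$ can be cut into blocks of length $q_m$ and a remainder shorter than $q_m$.

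Let $\phi_m$ and $w_m$ be given by Lemma \ref{lem_shadow} for $z^{(m)}$, and define
$$
g_m(e^{2\pi i\xi/q_m})=\phi_m(w_m+\xi)\ ,\qquad g_m(0)=0\ .
$$
These maps are univalent near $\overline\DD$ and omit $Z$. The points $jq_m\a$ are within $1$ of the points $jp_m$, which
run over the integers modulo $q_m$. So Lemma \ref{lem_shadow} and Theorem \ref{thm_size} show that
$\mu_m-(g_m)_*\Leb\to0$, where $\Leb$ is the normalized length on the unit circle.

Pass to any subsequence along which $g_m\to g$ locally uniformly in $\DD$. The limit is either $0$ or univalent.
Definition \ref{def_chart} with $j=1$ gives
$$
f(g(\zeta))=g(e^{2\pi i\a}\zeta)\ .
$$
The images of these maps have spherical area at most $4\pi$. By the Cauchy--Schwarz inequality, for $0<t<1$,
$$
\int\sigma\big(g_m(\zeta),g_m(t\zeta)\big)^2\,d\Leb(\zeta)\leq2\log\frac1t\ ,
$$
and the same holds for the radial limits of $g$. Hence $(g_m)_*\Leb\to g_*\Leb$, and so $\mu_m\to g_*\Leb$.

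If $f$ is not linearizable, then $g=0$ and the limit is $\delta_0$. Otherwise $g(\DD)\subset\D$, and $h_\D^{-1}\circ g$
commutes with an irrational rotation. So $g(\zeta)=h_\D(a\zeta)$ with $|a|\leq1$. The limit measure is supported in
$\Lambda-\D$, which forces $|a|=1$. In both cases $g_*\Leb=\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_crit}]
There is no critical point in $\D$, so it is enough to find one in $\Lambda$. If $q_{n+1}/q_n$ is bounded, then $f$ is
linearizable by Siegel's theorem (see \cite{Mi}). In this case we quote the theorem of G. Zhang \cite{Z}: the boundary of
a Siegel disk of a rational map, with rotation number of bounded type, is a quasicircle containing a critical point.
We conclude because $\partial\D\subset\Lambda$.

In the remaining case, which includes all Cremer points, take a sequence of maximal charts $\phi$ at levels $n$ for which
$q_{n+1}/q_n\to+\infty$. Suppose that $\Lambda$ contains no critical point. Then, for $n$ large, $U_n$ stays at a definite
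distance from the critical points. So there is $0<\eta\leq\eta_0$ such that, for $y\in U_n$, the branch of $f^{-1}$ sending
$f(y)$ to $y$ is defined on $B(f(y),\eta)$ and its image has diameter less than $1/10$.

Fix $A\geq4$ and take a standard pullback with this $\eta$. We show by induction, for $k\leq q$, that there is a branch
$G_k$ of $f^{-k}$ near $\overline{B^+}$ with $G_k(z_j)=y_k$ and $\diam G_k(B^+)<1/10$. If this holds for $k$, then
$G_k(B^-)=B_k$, so $G_k\circ\Gamma=\Gamma_k$. Thus $G_k(\partial B^+)\subset W_k\subset B(y_k,\eta)$. As $G_k(B^+)$ is a
small Jordan domain, its closure lies in $B(y_k,\eta)$, and we can pull back once more.

So $F$ is injective on $G_q(B^+)$ and maps it onto $B^+$. By the one-quarter theorem this set contains $B(y_q,cAs_j)$,
with $c$ independent of $A$. Here $y_q=\phi(w)$, where $f_q(w)=w_j$. Letting $A$ tend to infinity slowly, Lemma
\ref{lem_flat}(a) provides a flat sequence $(\phi,w)$. Put $x=\phi(w)$ and $r=|\phi'(w)|$ as before. By Lemma
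\ref{lem_flat}(b), the functions $F-\id$ and $T-\id$ are constant up to $o(r)$ on $D(x,Rr)$, for each $R$.

Fix a large $h$. On the circle of height $h$, identity \eqref{eq_comm} gives $|E\circ f_k-E|\leq C/h$ for all $k<q$, and
we have $|E'|\leq C/h$ near this circle. So the oscillation of $E$ on it is at most $C/h$. Its mean is $q(q\a-p)$, whose
modulus is less than $q_n/q_{n+1}=o(1)$. By \eqref{eq_koebe}, at the point $x'=\phi(\Re w+ih)$ we get
$$
|F(x')-x'|\leq\big(C/h+o(1)\big)\,|T(x')-x'|\ .
$$
Now $x'\in D(x,Rr)$ for some $R=R(h)$, and $|T(x)-x|\leq Cr$. Hence $|F(x)-x|\leq(C/h+o(1))\,r$, with $C$ independent of
$h$. Since $h$ is arbitrary, $F-\id=o(r)$ on each disk $D(x,Rr)$. Therefore $E=o(1)$ on the vertical segment from
$\Re w+2i$ to $\Re w+3i$. This contradicts Lemma \ref{lem_ext}.
\end{proof}

Theorem \ref{thm_main} follows by applying Theorem \ref{thm_lambda} to the critical point given by Theorem \ref{thm_crit}.

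\begin{proof}[Proof of Corollary \ref{cor_uni}]
Let $P(z)=z^d+a$, let $k$ be the period of the cycle, and apply the Theorems to $P^k$ at a point of the cycle. The set
$$
X=\bigcup_{j=0}^{k-1}P^j(\Lambda-\D)
$$
is compact and invariant, and all its orbits are equidistributed for $\frac1k\sum_{j<k}P^j_*\omega$. So this is the only
invariant probability measure on $X$. In particular $X$ does not contain the fixed point at infinity. Since $\Lambda-\D$
contains a critical point of $P^k$, the set $X$ contains the finite critical point of $P$, hence the closure of its orbit.
By a theorem of Lyubich \cite{L1}, when the Julia set is not the whole sphere, the distance from $P^j(z)$ to the closure of
the critical orbits tends to $0$ for almost every $z$ in the Julia set. For such $z$, any limit of the time averages is an
invariant probability measure on $X$, and the result follows.
\end{proof}

\end{document}
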